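\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cJ}{\mathcal J}
\DeclareMathOperator{\vol}{vol}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Almost every solution of the planar five-body problem is global}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for any five positive masses moving in the plane under Newtonian attraction, the initial conditions leading to a singularity form a set of Lebesgue measure zero. This settles the planar five-body case of the first problem in Simon's 1984 list. The corresponding result for four bodies was obtained by Saari in 1977.
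\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the \emph{almost everywhere global existence problem} of celestial mechanics. It asks whether the singular solutions of the Newtonian $N$-body problem fill a null set in phase space, and it opens Simon's list \cite[Problem 1A]{simon}.

A singular solution either ends in a collision or becomes unbounded in finite time. Collisions have measure zero for every $N$, by the work of Saari \cite{saari71,saari73}; see \cite{fk2,dq} for other potentials. Singularities of the second kind were constructed by Xia \cite{xia} for five bodies in space, by Gerver \cite{gerver91} for many bodies in the plane, and by Xue \cite{xue} and Gerver, Huang and Xue \cite{ghx} for four bodies in the plane. Saari \cite{saari77} proved that they have measure zero when $N=4$, see also \cite{knauf}. Recently, Quaschner \cite{quaschner} treated, for any $N$, the singularities whose unbounded subsystems consist of four bodies each and have distinct asymptotic directions. As he points out, the problem itself had been answered only for $N=4$.

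The four-body proofs rely on the fact that an unbounded singular solution becomes nearly collinear. With five bodies no such rigidity is expected. In the heuristic planar model of Gerver \cite{gerver84}, for instance, one body runs around an expanding triangle. Our aim is to solve the planar five-body case with no assumption on the masses or on the geometry of the motion.

\subsection{Main result}
Fix masses $m_1,\dots,m_5>0$. By Galilean invariance we may work in
\[
X:=\Bigl\{q\in(\R^2)^5 \;\Big|\; \sum m_iq_i=0\Bigr\},\qquad \|q\|^2:=\sum m_i|q_i|^2 .
\]
The phase space $\Omega$ is the set of $x=(q,\dot q)\in X\times X$ with $q_i\neq q_j$ for $i\ne j$. Newton's equations
\begin{equation}\label{eq:Newton}
\ddot q_i=\sum_{j\neq i}m_j\frac{q_j-q_i}{|q_j-q_i|^3}
\end{equation}
preserve the Lebesgue measure $\vol$ on $\Omega$, as well as the energy and the angular momentum
\[
H=\tfrac12\|\dot q\|^2-U,\qquad J=\sum m_i\,q_i\wedge\dot q_i,\qquad\text{where}\quad U=\sum_{i<j}\frac{m_im_j}{|q_i-q_j|}.
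\]

\begin{theorem}\label{thm:Main}
For every choice of five positive masses and for Lebesgue almost every $x\in\Omega$, the solution of \eqref{eq:Newton} with initial condition $x$ is defined for all $t\in\R$.
\end{theorem}

Planar initial conditions form a null set in the spatial phase space, so no almost everywhere statement in $\R^3$ would imply Theorem \ref{thm:Main}.

Let $T=T(x)\in(0,\infty]$ be the forward existence time. The sets $\{T\le n\}$ are closed, and a closed null set is nowhere dense. The same holds in negative time, which gives:

\begin{corollary}
The initial conditions of the planar five-body problem whose solution is defined on $\R$ form a dense $G_\delta$ subset of $\Omega$.
\end{corollary}

We use two classical results. The first is von Zeipel's theorem \cite{mcgehee}: if $T<\infty$, then as $t\to T$ either $q(t)$ converges in $X$ or $\|q(t)\|\to\infty$. The second is Saari's theorem \cite{saari71,saari73}: the initial conditions for which $T<\infty$ and $q(t)$ converges form a null set (see \cite{fk2} for a proof in every dimension $\geq 2$). By reversibility, it is therefore enough to show that for each $L\geq1$ the set
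\begin{equation}\label{eq:A}
A:=\Bigl\{x\in\Omega \;\Big|\; |H|\le L,\ |J|\le L,\ T\le L,\ \lim_{t\to T}\|q(t)\|=\infty\Bigr\}
\end{equation}
has measure zero.

\subsection{Separation sections}
We bound the measure of $A$ by the flux of $\vol$ through transverse sections which its orbits must cross. In celestial mechanics this is the Poincar\'e surface method of Fleischer and Knauf \cite{fk1,fk2}. The same principle is applied to singular isotropic foliations in \cite{bpr}.

We group the bodies into clusters by means of Graf's partition \cite{graf}, and we wait until the speed of the clusters first reaches a large value $V$. Going back in time from this record, we find a moment at which two clusters separate at high speed. Outside a small set of initial conditions, the system then consists of a tight binary and three single bodies. Such states make up our \emph{separation sections}. If the four clusters are not precisely aimed at each other, they move almost freely and cannot reach infinity in finite time. Hence only a small part of each section is met by orbits of $A$, and we never have to describe the later encounters.

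\subsection{The critical exponent}
If the system has size at most $R$ at the record time, the flux through the relevant part of the sections is of order at most
\begin{equation}\label{eq:Critical}
(R/V)^2\,(\log V)^2 .
\end{equation}
The natural a priori bound is only $R=O(V)$. Thus the planar five-body problem is critical for the method: no power of $V$ is gained, and the flux bounds do not tend to zero.

Two points allow us to conclude. First, along each singular solution the ratios $R/V$ are \emph{summable} over the dyadic values of $V$ (Lemma \ref{lem:Sum}). For each $\alpha>0$ this gives $R\le\alpha V/\log_2V$ for a set of scales of full logarithmic density. Second, our criterion for free motion (Definition \ref{def:Clear}) takes into account a weak deflection which steers a cluster onto another one, and it loses only the two logarithms in \eqref{eq:Critical}. This is a loss that summability can absorb. A sixth body would contribute a further factor $(VR)^2$, and we make no claim for $N\geq6$.

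\subsection{Paper structure}
Section \ref{sec:Clusters} studies clusters and record times along a single solution. The separation sections are introduced in Section \ref{sec:Sections}, and their flux is estimated in Section \ref{sec:Flux}. Section \ref{sec:Proof} completes the proof of Theorem \ref{thm:Main}.

The number $L$ is fixed from now on. We write $f\lesssim g$ or $f=O(g)$ if $|f|\le Cg$, and $f\asymp g$ if $f\lesssim g\lesssim f$. The constants depend on the masses and on $L$. We shall choose parameters $\varepsilon, M,\Lambda,K$, in this order, and constants may depend on a parameter only after it has been fixed. They never depend on $x$ or on the numbers $k,l,\alpha$ below.

\section{Clusters and record times}\label{sec:Clusters}

\subsection{Clusters}
Let $\cC$ be a partition of $\{1,\dots,5\}$ into $|\cC|$ blocks. Denote by $\Pi_\cC:X\to X$ the orthogonal projection which replaces each $q_i$ by the barycenter of its block, and set $I_\cC(q):=\|q-\Pi_\cC q\|^2$. This is comparable to the square of the largest diameter of a block. Hence there is $C_0\geq1$ such that
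\[
I_{\cC\vee\cD}\le C_0(I_\cC+I_\cD)
\]
for all $\cC,\cD$, where $\cC\vee\cD$ is their finest common coarsening. Merging two blocks increases $I_\cC$ by their reduced mass times the squared distance of their barycenters.

Set $\delta:=1/(8C_0)$. Given $r>0$, we call $\cC$ \emph{active} at $q$ if it minimizes
\[
f_\cC(q):=I_\cC(q)-r^2\delta^{|\cC|}
\]
among all partitions. This construction is due to Graf \cite{graf}, see also \cite[Section 3]{fk2}. We recall its basic properties with a proof.

\begin{lemma}\label{lem:Graf}
There is $C_1\geq 1$ such that the following holds whenever $\cC$ is active at $q$.
\begin{itemize}
\item[(i)] Two bodies in the same block are at distance at most $C_1r$, and two bodies in different blocks are at distance at least $r/C_1$.
\item[(ii)] If $\cD$ is also active at $q$, then one of $\cC,\cD$ refines the other.
\end{itemize}
\end{lemma}

\begin{proof}
Comparison with the finest partition gives $I_\cC\le r^2\delta^{|\cC|}$, whence the first half of (i). If a partition $\cD$ does not refine $\cC$, then $\cC\vee\cD$ has fewer blocks than $\cC$, so
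\[
I_{\cC\vee\cD}\geq r^2\bigl(\delta^{|\cC|-1}-\delta^{|\cC|}\bigr)\geq4C_0r^2\delta^{|\cC|},\qquad\text{and thus}\qquad I_\cD\geq3r^2\delta^{|\cC|}.
\]
Taking for $\cD$ the partition whose only nontrivial block is a given pair, we get the second half of (i). If $\cD$ is active and $|\cD|\geq|\cC|$, then $I_\cD\le r^2\delta^{|\cC|}$, so $\cD$ refines $\cC$.
\end{proof}

Let $M\geq1$ be a large parameter, which will be fixed in Lemma \ref{lem:Transport}. For an integer $k\geq1$ we set
\[
V:=2^k,\qquad r:=M/V^2 .
\]
Let $x\in A$. The functions $t\mapsto f_\cC(q(t))$ are real-analytic on $[0,T)$. We can therefore choose an active partition $\cC(t)$ which is right-continuous in $t$ and has finitely many jumps on each compact subinterval. Its blocks are the \emph{clusters} at time $t$, and
\[
u(t):=\Pi_{\cC(t)}\dot q(t)
\]
is the \emph{cluster velocity}. Both depend on $k$. The next lemma says that $u$ controls the motion of each body, however often the clusters change.

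\begin{lemma}\label{lem:Lip}
Let $S$ be a set of bodies which is a union of clusters at every time of an interval $\cT$. Let $e\in\R^2$ and $\sigma>0$ be such that $|u_i(t)-e|\le\sigma$ for all $i\in S$ and almost all $t\in\cT$. Then
\[
|q_i(t)-q_i(s)-(t-s)e|\lesssim\sigma|t-s|+r\qquad\forall i\in S,\ \forall s,t\in\cT .
\]
\end{lemma}

\begin{proof}
We use a frame moving with velocity $e$. After subdividing $\cT$, it suffices to prove the following: if $|S|\le n$ and $\cT$ has length at most $r/\sigma$, then each body of $S$ moves by at most $c_nr$. The barycenter of $S$ moves by at most $r$, so we may take $c_1=1$.

Let $n\geq2$ and $c':=n(2c_{n-1}+C_1+1)$. If $S$ has diameter at most $c'r$ throughout $\cT$, then each body moves by at most $(2c'+1)r$. Otherwise, at some time $S$ splits into two nonempty parts at distance greater than $c'r/n$. Consider the largest subinterval of $\cT$ around this time on which their distance exceeds $C_1r$. There both parts are unions of clusters. By induction each body moves by at most $c_{n-1}r$, so the distance stays above $(C_1+1)r$. Hence the subinterval is all of $\cT$, and $c_n=2c'+1$ works.
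\end{proof}

\subsection{Record times}
Since $q$ is unbounded on the finite interval $[0,T)$, Lemma \ref{lem:Lip} shows that $u$ is unbounded. By right-continuity, we may define
\[
t_k:=\min\bigl\{t\in[0,T)\;\big|\;\|u(t)\|\geq V\bigr\},\qquad R_k:=\max_{0\le t\le t_k}\|q(t)\| .
\]

\begin{lemma}\label{lem:Sum}
For every $x\in A$ we have $\sum_k2^{-k}R_k<\infty$.
\end{lemma}

\begin{proof}
Let $s_k:=\max(t_1,\dots,t_k)$ and $a_k:=2^{-k}\max_{[0,s_k]}\|q\|$. If $s_{k-1}<s_k$, then $s_k=t_k$, and Lemma \ref{lem:Lip} applies on $[s_{k-1},s_k]$ with $e=0$ and $\sigma\asymp2^k$. In all cases,
\[
a_k\le\tfrac12a_{k-1}+C\bigl(s_k-s_{k-1}+M8^{-k}\bigr).
\]
Since $s_k\le L$, the last term is summable. Hence so is $a_k$, and $2^{-k}R_k\le a_k$.
\end{proof}

We now locate a fast separation before the record time.

\begin{lemma}\label{lem:Separation}
Assume that $M$ is large enough. For every $x\in A$ and every large $k$, there are a time $\tau\in(0,t_k]$ and an integer $l\geq k$ with the following properties. Here $v:=2^l$, $\cC^+:=\cC(\tau)$, and $\cC^-$ is the value of $\cC(t)$ just before $\tau$.
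\begin{itemize}
\item[(i)] The partition $\cC^+$ strictly refines $\cC^-$.
\item[(ii)] We have $\|\Pi_{\cC^-}\dot q(\tau)\|\le V$ and $v/2\le\|u(\tau)\|\le2v$.
\item[(iii)] There are $i,j$ in one block of $\cC^-$ such that $|u_i(\tau)-u_j(\tau)|\gtrsim v$.
\end{itemize}
Moreover, $\tau\to T$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Set $\nu:=\|u(t_k)\|$ and define $l$ by $v\le\nu<2v$. Note that $\|u\|\le\nu$ on $[0,t_k]$.

\medskip\noindent
\textbf{Groups of velocities.} Let $\varepsilon\in(0,1/2)$ be small. Among the partitions $\cG$ with $I_\cG(u(t_k))\le\varepsilon^{2|\cG|}\nu^2$, choose one with the fewest blocks, and call these blocks \emph{groups}. The finest partition qualifies and the coarsest does not, so $2\le|\cG|\le5$. Set
\[
\sigma:=\varepsilon^{|\cG|}\nu,\qquad u^\circ:=\Pi_\cG u(t_k).
\]
Then $\|u(t_k)-u^\circ\|\le\sigma$. Merging two groups raises $I_\cG(u(t_k))$ above $\sigma^2/\varepsilon^2$, so
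\begin{equation}\label{eq:Gap}
|u^\circ_i-u^\circ_j|\gtrsim\sigma/\varepsilon\qquad\text{for $i,j$ in different groups.}
\end{equation}
For small $\varepsilon$, bodies in different groups thus have different cluster velocities at time $t_k$, and $\cC(t_k)$ refines $\cG$. Let $\tau\in[0,t_k]$ be the smallest time such that $\cC(t)$ refines $\cG$ for all $t\in[\tau,t_k]$. On this interval $\bar u:=\Pi_\cG u=\Pi_\cG\dot q$ is smooth, and $\bar u(t_k)=u^\circ$.

\medskip\noindent
\textbf{The groups persist.} We claim that
\begin{equation}\label{eq:Persist}
\|\bar u(t)-u^\circ\|\le\sigma^2/\nu
\end{equation}
on $[\tau,t_k]$. Suppose that \eqref{eq:Persist} holds on a subinterval $\cT=[t',t_k]$. Since $\nu^2-\sigma^2\le\|u^\circ\|^2\le\nu^2$, we have $\|\bar u\|^2\geq\nu^2-3\sigma^2$ on $\cT$. The bound $\|u\|\le\nu$ then gives $\|u-\bar u\|^2\le3\sigma^2$, hence
\begin{equation}\label{eq:Spread}
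\|u(t)-u^\circ\|\le3\sigma\qquad\forall t\in\cT .
\end{equation}
Let $i,j$ lie in different groups and write $q_{ij}:=q_i-q_j$. Apply Lemma \ref{lem:Lip} to each group and use \eqref{eq:Gap}. If $\varepsilon$ is small enough in terms of the masses, we obtain
\begin{equation}\label{eq:Apart}
|u_i(t)-u_j(t)|\geq\sigma,\qquad|q_{ij}(t)-q_{ij}(s)|\geq\sigma|t-s|-Cr\qquad\forall s,t\in\cT .
\end{equation}
We fix such an $\varepsilon$. Take for $s$ a minimum point of $|q_{ij}|$ on $\cT$. Since also $|q_{ij}|\geq r/C_1$, we get $|q_{ij}(t)|\gtrsim r+\sigma|t-s|$. Only the forces between different groups contribute to the derivative of $\bar u$. Therefore, on $\cT$,
\[
\|\bar u-u^\circ\|\lesssim\frac1{r\sigma}\le\frac{\nu^2}{M\sigma}\le\frac{1}{M\varepsilon^{15}}\,\frac{\sigma^2}{\nu}.
\]
For large $M$ this improves \eqref{eq:Persist} by a factor $2$, and the claim follows by continuity. In particular, \eqref{eq:Spread} and \eqref{eq:Apart} hold on $[\tau,t_k]$.

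\medskip\noindent
\textbf{Conclusion.} We have $\|\dot q(\tau)\|\geq\|u(\tau)\|\geq\|\bar u(\tau)\|\geq\nu/2\geq V/2$. Hence $\tau\to T$, and $\tau>0$ for large $k$. By minimality of $\tau$, the partition $\cC^-$ does not refine $\cG$, while $\cC^+$ does. Both are active at $q(\tau)$, so Lemma \ref{lem:Graf}(ii) gives (i). The first bound in (ii) holds because $\|u\|<V$ before $\tau$, and the second because $\nu/2\le\|u(\tau)\|\le\nu$. Finally, some block of $\cC^-$ meets two groups, and \eqref{eq:Apart} gives (iii).
\end{proof}

\section{Separation sections}\label{sec:Sections}

\subsection{Definition of the sections}
A \emph{labeling} is an ordered partition of the bodies into four blocks $a,b,c,d$. Exactly one block is a pair. We call it the \emph{binary} and denote it also by $B$. For a block $s$, let $m_s$ be its mass and $z_s$ its barycenter. Let $z_o$ be the barycenter of $a\cup b$ and $\xi$ the relative position of the two bodies of $B$. Together with $\xi$, the vectors
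\[
\eta:=z_b-z_a,\qquad y_1:=z_c-z_o,\qquad y_2:=z_d-z_o
\]
are linear coordinates on $X$. We write $m_{ab}:=m_a+m_b$, and we denote by $\mu_B$ and $\mu_{ab}$ the reduced masses associated with $\xi$ and $\eta$. The internal energy of the binary is $\mu_BE$, where $E:=|\dot\xi|^2/2-m_B/|\xi|$. Note that
\begin{equation}\label{eq:Tight}
-E\gtrsim v^2\quad\Longrightarrow\quad|\xi|\lesssim v^{-2}\quad\text{and}\quad|\xi||\dot\xi|\lesssim v^{-1}.
\end{equation}

Let $D$ be the distance from $z_B$ to the nearest body outside $B$. Let $\Phi$ be the sum of $|q_i-q_j|^{-2}$ over the pairs which are not contained in one of the sets $a\cup b$, $c$, $d$. As long as $2|\xi|\le\min(D,|\eta|)$, Taylor's formula in \eqref{eq:Newton} gives
\begin{equation}\label{eq:Motion}
\ddot\eta=-m_{ab}\frac{\eta}{|\eta|^3}+O\Bigl(\frac{|\xi|^2}{|\eta|^4}+\Phi\Bigr),\qquad\ddot y_n=O(\Phi),\qquad\dot E=O\Bigl(\frac{|\xi||\dot\xi|}{D^3}\Bigr).
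\end{equation}
The first equation has no term linear in $\xi$, because we expand around the barycenter of $B$.

Fix $\alpha\in(0,1]$ and set
\[
R:=\alpha V/k .
\]
From now on $k$ is large in terms of $\alpha$ and of all the parameters. In particular $1\le R\le V$. As before, $v=2^l$ with $l\geq k$. The constant $C_2$ below is provided by Lemma \ref{lem:Transport}.

\begin{definition}\label{def:Section}
For a given labeling, the \emph{separation section} $\Sigma_{k,l}$ is the set of points of $\Omega$ such that:
\begin{itemize}
\item[(i)] $|\eta|=1/V$, $\ \eta\cdot\dot\eta>0$, $\ v/C_2\le|\dot\eta|\le C_2v$, and $|\eta\wedge\dot\eta|\le C_2v/V^2$;
\item[(ii)] $E\le-v^2/C_2$;
\item[(iii)] $\min(|y_1|,|y_2|,|y_1-y_2|)\geq4/V$, and $|y_n|\le C_2R$, $\ |\dot y_n|\le C_2V$ for $n=1,2$;
\item[(iv)] $|H|\le L$ and $|J|\le L$.
\end{itemize}
\end{definition}

\subsection{Reaching a section}
Let $\tau$ and $l$ be given by Lemma \ref{lem:Separation}. We distinguish two cases, according to whether or not
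\begin{equation}\label{eq:Three}
I_\cD(q(\tau))>\Lambda^2/V^2\qquad\text{for every partition $\cD$ with two blocks.}
\end{equation}

\begin{lemma}\label{lem:Transport}
The constants $M,\Lambda,C_2\geq 1$ can be chosen so that the following holds for every $x\in A$ and all large $k$ (depending on $x$). If $R_k\le R$ and \eqref{eq:Three} is satisfied, then the forward orbit of $x$ meets $\Sigma_{k,l}$ for some labeling.
\end{lemma}

\begin{proof}
At time $\tau$ the barycenters of the clusters have kinetic energy at least $v^2/8$. The potential between different clusters is $O(1/r)=O(v^2/M)$. Since $|H|\le L$, for large $M$ and $k$ the internal energies of the clusters add up to at most $-v^2/16$. In particular $|\cC^+|\le4$. On the other hand $I_{\cC^-}(q(\tau))\le r^2<V^{-2}$, so \eqref{eq:Three} forces $|\cC^-|\geq3$. By Lemma \ref{lem:Separation}(i), there is a labeling such that
\[
\cC^+=\{a,b,c,d\},\qquad\cC^-=\{a\cup b,c,d\}.
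\]
The function $f_{\cC^-}-f_{\cC^+}=\mu_{ab}|\eta|^2-r^2(\delta^3-\delta^4)$ vanishes at time $\tau$ and is nonpositive just before. Using also Lemma \ref{lem:Separation}(ii)--(iii) and \eqref{eq:Three}, we find that at time $\tau$
\begin{gather*}
|\eta|\asymp r,\qquad\eta\cdot\dot\eta\geq0,\qquad|\dot\eta|\asymp v,\qquad-E\gtrsim v^2,\\
|y_n|\lesssim R,\qquad|\dot y_n|\lesssim V,\qquad\min(|y_1|,|y_2|,|y_1-y_2|)\gtrsim\Lambda/V .
\end{gather*}

Let $\cT\subset[\tau,T)$ be the maximal interval starting at $\tau$ on which $|\eta|\le1/V$ and
\begin{equation}\label{eq:Boot1}
|\dot\eta-\dot\eta(\tau)|\le\frac{|\dot\eta(\tau)|}{10},\qquad E\le\frac{E(\tau)}2,\qquad\min(|y_1|,|y_2|,|y_1-y_2|)\geq\frac4V .
\end{equation}
On $\cT$ we have $|\eta|\asymp r+v(t-\tau)$, so $\cT$ has length $O(1/(Vv))$. By \eqref{eq:Tight} we have $|\xi|\lesssim r/M$, so $2|\xi|\le|\eta|$ for large $M$. Moreover $D\geq|\eta|$ and $\Phi\lesssim V^2$. Integrating \eqref{eq:Motion} over $\cT$, we get
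\begin{gather*}
|\dot\eta-\dot\eta(\tau)|\lesssim\frac1{rv}+\frac Vv\le\frac vM+1,\qquad|E-E(\tau)|\lesssim\frac1{r^2v^2}\le\frac{v^2}{M^2},\\
|\dot y_n-\dot y_n(\tau)|\lesssim1,\qquad|y_n-y_n(\tau)|\lesssim1/V .
\end{gather*}
We now fix $M$ and $\Lambda$ so large that, for large $k$, these bounds make the inequalities \eqref{eq:Boot1} strict. As $q$ is bounded on $\cT$, this interval ends before $T$, necessarily at a time when $|\eta|=1/V$.

At that time $\eta\cdot\dot\eta>0$, by the first inequality in \eqref{eq:Boot1} and because $|\eta(\tau)|\lesssim V^{-2}$. Finally, on $\cT$ the derivative of $\eta\wedge\dot\eta$ is $O(v^{-4}|\eta|^{-3}+V)$, so
\[
|\eta\wedge\dot\eta|\lesssim rv+v^{-5}r^{-2}+v^{-1}\lesssim v/V^2 .
\]
All the conditions of Definition \ref{def:Section} hold for a suitable $C_2$.
\end{proof}

The other case occurs only on a small set.

\begin{lemma}\label{lem:Two}
For every large $k$ there is a measurable set $N'_k\subset\Omega$ with $\vol(N'_k)\lesssim\alpha$ and with the following property. For every $x\in A$ and all large $k$ (depending on $x$), if $R_k\le R$ and \eqref{eq:Three} fails, then $x\in N'_k$.
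\end{lemma}

\begin{proof}
Suppose that \eqref{eq:Three} fails for $\cD$, and let $\cT:=[\tau-V^{-2},\tau-V^{-2}/2]$. Since $\tau\to T$, for large $k$ we have $\cT\subset[0,t_k)$ and $1\le\|q\|\le R$ on $\cT$. By Lemma \ref{lem:Lip}, $I_\cD\le C_3V^{-2}$ on $\cT$ for some constant $C_3$. The two blocks of $\cD$ are then at distance $\gtrsim1$. Hence $\cC(t)$ refines $\cD$, and $\|\Pi_\cD\dot q\|\le V$.

The Lagrange--Jacobi identity $\frac{d^2}{dt^2}\|q\|^2=4H+2U$ gives
\[
\int_0^\tau(\tau-t)\,U\,dt\le\tfrac12R^2+C(x)\le V^2
\]
for large $k$, where $C(x)$ does not depend on $k$. So $\int_\cT U\,dt\le2V^4$, and $U\le V^7$ on at least half of $\cT$. The orbit of $x$ therefore spends time at least $V^{-2}/4$ in
\[
Z_\cD:=\bigl\{|H|,|J|\le L,\ \ 1\le\|q\|\le R,\ \ I_\cD(q)\le C_3V^{-2},\ \ \|\Pi_\cD\dot q\|\le V,\ \ U\le V^7\bigr\}.
\]
Let $N'_k$ be the set of all points of $\Omega$ whose orbit spends that much time in $\bigcup_\cD Z_\cD$ during $[0,\min(T,L))$. By the theorems of Liouville and Fubini,
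\[
\vol(N'_k)\le4LV^2\sum_\cD\vol(Z_\cD).
\]

It remains to show that $\vol(Z_\cD)\lesssim\alpha V^{-2}$. Write $q=(y,\zeta)\in\R^2\times\R^6$ in orthonormal coordinates, where $y$ represents $\Pi_\cD q$. On $Z_\cD$ we have $1/2\le|y|\le R$ and $|\zeta|\lesssim1/V$. Moreover $J=y^\perp\cdot\dot y+\zeta^\perp\cdot\dot\zeta$, where $\perp$ denotes the rotation of all bodies by a right angle.

Fix $q$. The component of $\dot\zeta$ along $\zeta^\perp$ ranges over an interval of length $O((1+U)^{1/2})$. Given this component, the conditions $|J|\le L$ and $|\dot y|\le V$ confine $\dot y$ to a set of area $O(V/|y|)$. Given also $\dot y$, the condition $|H|\le L$ confines the five other components of $\dot\zeta$ to a spherical shell of volume $O((1+U)^{3/2})$. The admissible velocities thus have volume $O((1+U)^2V/|y|)$.

Now $(1+U)^2\lesssim1+\sum|q_i-q_j|^{-2}$, where the sum runs over the pairs inside a block of $\cD$. For these pairs $V^{-7}\lesssim|q_i-q_j|\lesssim V^{-1}$. Hence the integral of $(1+U)^2$ with respect to $\zeta$ is $O(kV^{-4})$. Integrating in $y$, we get $\vol(Z_\cD)\lesssim kV^{-4}\cdot VR=\alpha V^{-2}$.
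\end{proof}

\section{The flux of singular orbits}\label{sec:Flux}

We fix a labeling throughout this section, which is devoted to the following estimate.

\begin{proposition}\label{prop:Flux}
For every large $k$ and every $l\geq k$, the points of $A$ whose forward orbit meets $\Sigma_{k,l}$ are contained in a measurable set of volume $O\bigl(l^2R^2/(vV)\bigr)$.
\end{proposition}

We first attach five straight lines to each point of $\Sigma_{k,l}$. Next we give a condition on these lines under which the motion stays bounded. Then we measure the set where this condition fails.

\subsection{Reference lines}
Take a point of $\Sigma_{k,l}$. Let $\bar\eta$ be the solution of the Kepler equation $\ddot{\bar\eta}=-m_{ab}\bar\eta/|\bar\eta|^3$ with initial data $(\eta,\dot\eta)$. We have $\eta\cdot\dot\eta>0$, and $|\eta||\dot\eta|^2\gtrsim V$ is large. As in the proof of Lemma \ref{lem:Transport}, it follows that $|\bar\eta|\gtrsim1/V+vs$ after any time $s\geq0$. Hence $\dot{\bar\eta}$ has a limit $w$, and
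\[
|\dot{\bar\eta}-w|\lesssim\frac1{v(1/V+vs)} .
\]
In particular $|w-\dot\eta|\lesssim V/v$. By Definition \ref{def:Section}(i), this gives $|w|\asymp v$, $|\eta\wedge w|\lesssim v/V^2$ and $\eta\cdot w\asymp v/V$. Thus
\[
t_*:=\frac{\eta\cdot w}{|w|^2}\asymp\frac1{Vv},\qquad|\eta-t_*w|\lesssim V^{-2}.
\]
We reset the clock so that the solution passes through our point at time $t_*$. The bounds above yield
\begin{equation}\label{eq:Kepler}
|\bar\eta(t)|\gtrsim vt,\qquad|\bar\eta(t)-tw|\lesssim l/V^2\qquad\forall t\in[t_*,L+1].
\end{equation}

Let $\bar y_n(t)=p_n+tw_n$ be the uniform motion which agrees with $y_n$ to first order at time $t_*$. In terms of the point of the section,
\begin{equation}\label{eq:Shear}
w_n=\dot y_n,\qquad p_n=y_n-t_*\dot y_n,\qquad\text{so that}\quad|p_n|\lesssim R,\quad|w_n|\lesssim V .
\end{equation}
We have $z_a=z_o+\lambda_a\eta$ and $z_b=z_o+\lambda_b\eta$, with $\lambda_a=-m_b/m_{ab}$ and $\lambda_b=m_a/m_{ab}$. To each of the five pairs of blocks $\kappa\in\{ac,bc,ad,bd,cd\}$ we attach the line $\gamma_\kappa(t):=p_\kappa+tw_\kappa$ which predicts their relative position. Explicitly, for $s\in\{a,b\}$,
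\[
\gamma_{sc}(t)=p_1+t(w_1-\lambda_sw),\qquad\gamma_{sd}(t)=p_2+t(w_2-\lambda_sw),\qquad\gamma_{cd}=\bar y_2-\bar y_1 .
\]
Set $G_\kappa:=p_\kappa\wedge w_\kappa$. When $w_\kappa\ne0$, the distance from the line to the origin is $\beta_\kappa:=|G_\kappa|/|w_\kappa|$.

\subsection{A criterion for free motion}
Let $K\geq1$ be our last parameter.

\begin{definition}\label{def:Clear}
A point of $\Sigma_{k,l}$ is \emph{clear} if, for all distinct $\kappa,\kappa'$ among the five pairs,
\begin{align}
&w_\kappa\neq0\quad\text{and}\quad\beta_\kappa\geq Kl\bigl(V^{-2}+|w_\kappa|^{-2}\bigr),\label{eq:C1}\\
&|G_\kappa G_{\kappa'}|\geq KR.\label{eq:C2}
\end{align}
\end{definition}

Condition \eqref{eq:C1} excludes a direct close encounter. Condition \eqref{eq:C2} prevents the deflection caused by one pair from creating a close encounter of another pair.

\begin{lemma}\label{lem:Clear}
If $K$ and $k$ are large enough, then no clear point lies on the forward orbit of a point of $A$.
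\end{lemma}

\begin{proof}
Consider the solution through a clear point. Since $t_*\le1$, it suffices to show that $q$ is bounded on the part of $[t_*,L+1]$ where the solution exists. Set
\[
e:=|\eta-\bar\eta|+|y_1-\bar y_1|+|y_2-\bar y_2| .
\]
Let $\cT$ be the maximal subinterval of that part, starting at $t_*$, on which
\begin{equation}\label{eq:Boot2}
E\le\tfrac12E(t_*),\qquad e\le\tfrac14\min\bigl(|\bar\eta|,\min_\kappa|\gamma_\kappa|\bigr).
\end{equation}
These inequalities bound $q$. So we only have to show that they are strict on $\cT$.

On $\cT$ we have $|\xi|\lesssim v^{-2}$. By \eqref{eq:Kepler} and \eqref{eq:C1}, two bodies taken in the two blocks of $\kappa$ are at distance at least $|\gamma_\kappa|-e-Cl/V^2\geq|\gamma_\kappa|/2$, if $K$ is large. Therefore $\Phi\lesssim\sum_\kappa|\gamma_\kappa|^{-2}$ and $D\gtrsim\min(|\bar\eta|,\min_\kappa|\gamma_\kappa|)$, and \eqref{eq:Motion} applies for large $K$ and $k$. Set
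\[
F_\kappa(t):=\int_{t_*}^t\frac{t-s}{|\gamma_\kappa(s)|^2}\,ds,\qquad F(t):=\frac t{V^2}+\sum_\kappa F_\kappa(t).
\]
The term $|\xi|^2|\eta|^{-4}$ has integral $O(v^{-8}t_*^{-3})=O(V^{-2})$. Integrating \eqref{eq:Motion} twice, we get
\[
\frac{e(t)}t\lesssim\frac{F(t)}t+\int_{t_*}^t\frac{e(s)}{(vs)^3}\,ds\le\frac{F(t)}t+\frac1{v^3t_*}\,\sup_{t_*\le s\le t}\frac{e(s)}s .
\]
The function $F(t)/t$ is nondecreasing, and $1/(v^3t_*)\lesssim1/V$. For large $k$ the last term can be absorbed, and we obtain $e\lesssim F$ on $\cT$.

We now claim that
\begin{equation}\label{eq:Fsmall}
F\lesssim K^{-1}\min\bigl(|\bar\eta|,\min_\kappa|\gamma_\kappa|\bigr).
\end{equation}
The term $t/V^2$ satisfies this bound, by \eqref{eq:Kepler} and \eqref{eq:C1}. For the other terms we use
\begin{equation}\label{eq:Impulse}
\int_\R\frac{ds}{|\gamma_\kappa(s)|^2}=\frac\pi{|G_\kappa|},\qquad|G_\kappa|\geq K\Bigl(\frac{|w_\kappa|}{V^2}+\frac1{|w_\kappa|}\Bigr)\geq\frac KV .
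\end{equation}
First, $F_\kappa(t)\le\pi t/|G_\kappa|\lesssim vt/K\lesssim|\bar\eta(t)|/K$. Next, let $\kappa'\neq\kappa$. Since $p_\kappa\wedge\gamma_\kappa(t)=tG_\kappa$, condition \eqref{eq:C2} gives
\[
|\gamma_\kappa(t)|\gtrsim\frac{t|G_\kappa|}R\geq\frac{Kt}{|G_{\kappa'}|}\gtrsim KF_{\kappa'}(t).
\]
It remains to compare $F_\kappa$ with $|\gamma_\kappa|$. Write $|\gamma_\kappa(s)|^2=\beta_\kappa^2+|w_\kappa|^2(s-s_\kappa)^2$ and $t-s=(t-s_\kappa)+(s_\kappa-s)$. Then
\[
F_\kappa(t)\le\frac{\pi|t-s_\kappa|}{|w_\kappa|\beta_\kappa}+\frac1{|w_\kappa|^2}\log\frac{|\gamma_\kappa(t_*)|}{|\gamma_\kappa(t)|}\lesssim\frac{|\gamma_\kappa(t)|}{|w_\kappa|^2\beta_\kappa}+\frac l{|w_\kappa|^2}\lesssim\frac{|\gamma_\kappa(t)|}K .
\]
Here we used $|\gamma_\kappa(t_*)|\lesssim V$, $|\gamma_\kappa(t)|\geq\beta_\kappa\geq V^{-2}$ and \eqref{eq:C1}. This proves \eqref{eq:Fsmall}.

Finally, \eqref{eq:Tight}, \eqref{eq:Motion} and \eqref{eq:Impulse} give
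\[
|E-E(t_*)|\lesssim\frac1v\Bigl(\frac1{v^3t_*^2}+\sum_\kappa\frac1{\beta_\kappa|G_\kappa|}\Bigr)\lesssim1+\frac{v^2}{K^2}.
\]
Thus both inequalities in \eqref{eq:Boot2} are strict when $K$ and $k$ are large.
\end{proof}

\subsection{The points which are not clear}
We fix $K$ as in Lemma \ref{lem:Clear}. Let $m$ be the total mass. On $\Sigma_{k,l}$ we have
\begin{equation}\label{eq:J}
J=\mu_B\,\xi\wedge\dot\xi+\mu_{ab}\,\eta\wedge\dot\eta+J_0,\qquad J_0:=\sum_{n,n'}Q_{nn'}\,y_n\wedge\dot y_{n'}=\sum_{n,n'}Q_{nn'}\,p_n\wedge w_{n'},
\end{equation}
where $Q$ is the positive definite symmetric matrix with entries
\[
Q_{11}=m_c-m_c^2/m,\qquad Q_{22}=m_d-m_d^2/m,\qquad Q_{12}=-m_cm_d/m .
\]
The two expressions for $J_0$ agree because $Q$ is symmetric.

\begin{lemma}\label{lem:Volume}
Fix a vector $w$ with $|w|\asymp v$ and an interval $\cJ$ of length $O(1)$. Let $Y\subset\R^8$ be the set of $(p_1,p_2,w_1,w_2)$ with $|p_n|\lesssim R$, $|w_n|\lesssim V$ and $J_0\in\cJ$. The points of $Y$ which violate \eqref{eq:C1} or \eqref{eq:C2} form a set of measure $O(l^2VR^2)$.
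\end{lemma}

\begin{proof}
We begin with an estimate for the slices of $Y$. Fix $\kappa$ and the value of $(p_\kappa,w_\kappa)$. As remaining coordinates $(p',w')$ we take $(p_2,w_2)$ if $\kappa\in\{ac,bc\}$, and $(p_1,w_1)$ otherwise. Up to terms independent of $w'$, we have $J_0=(Q'p'-p'')\wedge w'$. Here $p''$ is a fixed vector, and $Q'>0$ is one of $Q_{22}$, $Q_{11}$, $Q_{11}+2Q_{12}+Q_{22}$. So the slice has measure
\begin{equation}\label{eq:Slice}
\lesssim\int_{|p'|\lesssim R}\frac{V\,dp'}{|Q'p'-p''|}\lesssim VR .
\end{equation}

\medskip\noindent
\textbf{Failure of \eqref{eq:C1}.} The vector $w_\kappa$ ranges over a disc of radius $O(V)$, on which $|w_\kappa|\lesssim v$. For given $w_\kappa\neq0$, the bad vectors $p_\kappa$ lie in a strip and satisfy $|p_\kappa|\lesssim R$. The bad pairs $(p_\kappa,w_\kappa)$ thus have measure
\[
\lesssim\int\Bigl(\frac{Rl}{V^2}+\min\Bigl(R^2,\frac{Rl}{|w_\kappa|^2}\Bigr)\Bigr)\,dw_\kappa\lesssim Rl^2 .
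\]
Together with \eqref{eq:Slice}, this gives the required bound.

\medskip\noindent
\textbf{Failure of \eqref{eq:C2}.} The part of $Y$ where $|p_1\wedge p_2|\le V^{-3}$ has measure $O(R^2V^{-3}\cdot V^4)=O(VR^2)$. Let $Y'$ be the rest of $Y$. On $Y'$ we have $|p_n|\gtrsim V^{-4}$. We claim that, for $\kappa\neq\kappa'$, the image of the Lebesgue measure on $Y'$ under $(G_\kappa,G_{\kappa'})$ has density $O(lVR)$. The lemma follows from this claim, because $|G_\kappa|\lesssim Rv$ and the set
\[
\bigl\{(s,s')\in\R^2\;\big|\;|s|,|s'|\lesssim Rv,\ |ss'|\le KR\bigr\}
\]
has area $O(lR)$. There are two cases.

\smallskip\noindent
\emph{Case 1: $\{\kappa,\kappa'\}$ is $\{ac,bc\}$ or $\{ad,bd\}$.} By symmetry we treat the first possibility. We have $G_{ac}-G_{bc}=p_1\wedge w$. For fixed $p_1$, the image of $dw_1$ under $G_{ac}$ has density $O(V/|p_1|)$. We integrate this over a line $\{p_1\wedge w=\text{const}\}$, with the coarea factor $1/|w|$ and in the range $V^{-4}\lesssim|p_1|\lesssim R$. The result is $O(lV/v)=O(l)$. By \eqref{eq:Slice}, the variables $(p_2,w_2)$ contribute a factor $O(VR)$.

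\smallskip\noindent
\emph{Case 2: all other choices.} Fix $p_1,p_2$ and consider the following linear forms in $(w_1,w_2)$:
\[
S_1=p_1\wedge w_1,\qquad S_2=p_2\wedge w_2,\qquad S_3=p_1\wedge w_2+p_2\wedge w_1 .
\]
Up to additive constants, $G_{ac}$ and $G_{bc}$ equal $S_1$, while $G_{ad}$ and $G_{bd}$ equal $S_2$. Moreover
\[
G_{cd}=S_1+S_2-S_3,\qquad J_0=Q_{11}S_1+Q_{22}S_2+Q_{12}S_3 .
\]
So $(G_\kappa,G_{\kappa'},J_0)$ is an affine function of $(S_1,S_2,S_3)$. Up to sign, its determinant is one of the nonzero constants
\[
Q_{12},\qquad Q_{11}+Q_{12}=m_cm_{ab}/m,\qquad Q_{22}+Q_{12}=m_dm_{ab}/m .
\]
The Gram determinant of $S_1,S_2,S_3$ is $(p_1\wedge p_2)^2(|p_1|^2+|p_2|^2)$. Their common level sets are lines, which meet the range of $(w_1,w_2)$ in length $O(V)$. After integrating $J_0$ over $\cJ$, we bound the density by a constant times
\[
\iint\frac{V\,dp_1\,dp_2}{|p_1\wedge p_2|\,\max(|p_1|,|p_2|)},
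\]
where $|p_n|\lesssim R$ and $|p_1\wedge p_2|>V^{-3}$. By symmetry we may assume $|p_2|\le|p_1|$. Decomposing $p_2$ along $p_1$ and its normal, we find $\int dp_2/|p_1\wedge p_2|\lesssim l$. Since $\int dp_1/|p_1|\lesssim R$, the claim follows.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Flux}}
Let $\Sigma^*\subset\Sigma_{k,l}$ be the Borel set of points which are not clear. By Lemma \ref{lem:Clear}, the points in question are obtained by flowing $\Sigma^*$ backwards for a time at most $L$. The flow preserves $\vol$ and is transverse to the hypersurface $\{|\eta|=1/V\}$ along $\Sigma^*$. The set swept out is therefore measurable, and its volume is at most $L$ times the flux through $\Sigma^*$.

Let $(\rho,\theta)$ be polar coordinates for $\eta$, and let $G:=\eta\wedge\dot\eta$. Then $d\eta\,d\dot\eta=d\rho\,d\dot\rho\,d\theta\,dG$. Up to a constant factor, the flux measure is
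\[
\dot\rho\,d\dot\rho\,d\theta\,dG\;dy\,d\dot y\;d\xi\,d\dot\xi,\qquad y=(y_1,y_2).
\]
Conservation of the Kepler energy gives $|w|^2=\dot\rho^2+G^2V^2-2m_{ab}V$. By rotation invariance, $\arg w-\theta$ depends only on $|w|$ and $G$. Hence $(w,G)$ determines $(\eta,\dot\eta)$ and $t_*$, and
\[
\dot\rho\,d\dot\rho\,d\theta\,dG=dw\,dG .
\]
We integrate in three steps.

First fix $(w,G,y,\dot y)$. Let $H_4$ be the energy of four point masses with the masses, positions and velocities of the blocks. It does not depend on $(\xi,\dot\xi)$. Since $D\geq1/V$ on the section,
\[
H=\mu_BE+H_4+O(|\xi|V^2)=\mu_BE+H_4+O(1).
\]
So $E$ lies in an interval of length $O(1)$ contained in $(-\infty,-v^2/C_2]$. For $h>0$, the set of $(\xi,\dot\xi)$ with $E\le-h$ has measure $2\pi^2m_B^2/h$. The admissible $(\xi,\dot\xi)$ therefore have measure $O(v^{-4})$.

Next fix only $(w,G)$. By \eqref{eq:J} and \eqref{eq:Tight}, $J_0=-\mu_{ab}G+O(1)$. The change of variables \eqref{eq:Shear} preserves measure. By Lemma \ref{lem:Volume}, the admissible $(y,\dot y)$ have measure $O(l^2VR^2)$.

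Finally, $|w|\lesssim v$ and $|G|\lesssim v/V^2$. The flux through $\Sigma^*$ is thus
\[
\lesssim v^{-4}\cdot l^2VR^2\cdot\frac{v^3}{V^2}=\frac{l^2R^2}{vV},
\]
which proves the proposition. \qed

\section{Proof of Theorem \ref{thm:Main}}\label{sec:Proof}

We have to show that the set $A$ in \eqref{eq:A} is null. Fix $\alpha\in(0,1]$, and let $k_0$ be so large that the volume bounds of Lemma \ref{lem:Two} and Proposition \ref{prop:Flux} hold for $k\geq k_0$. For such $k$, let $N_k$ be the union of $N'_k$ with the sets given by Proposition \ref{prop:Flux} for all labelings and all $l\geq k$. Since $R=\alpha V/k$,
\begin{equation}\label{eq:Nk}
\vol(N_k)\lesssim\alpha+\alpha^2\sum_{l\geq k}\frac{l^2}{k^2}\,2^{k-l}\lesssim\alpha .
\end{equation}

Let $x\in A$. By Lemmas \ref{lem:Transport} and \ref{lem:Two}, the point $x$ belongs to $N_k$ for every large $k$ such that $R_k\le\alpha2^k/k$. The remaining large indices satisfy $1/k<\alpha^{-1}2^{-k}R_k$, so the sum of their reciprocals is finite by Lemma \ref{lem:Sum}. Consequently, the measurable functions
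\[
\varphi_n:=\frac1{\log n}\sum_{k=k_0}^n\frac1k\,\mathbf 1_{N_k}
\]
converge to $1$ at every point of $A$. By Fatou's lemma and \eqref{eq:Nk}, the outer measure of $A$ is at most
\[
\liminf_{n\to\infty}\int_\Omega\varphi_n\,d\vol\le C\alpha .
\]
Neither $A$ nor $C$ depends on $\alpha$. Letting $\alpha\to0$, we conclude that $A$ has measure zero. \qed

\end{document}
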